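\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Ha}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{On eventual and partial regularity of radial solutions of supercritical defocusing wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The energy supercritical defocusing wave equation has global weak solutions, and its smooth solutions are now known to blow up in some cases. We describe the radial weak solutions beyond their singularities, in all dimensions $d\geq 3$ and for all odd supercritical powers. For arbitrary compactly supported data of finite energy, every radial weak solution obeying the strong energy inequality is smooth inside an explicit forward light cone, decays pointwise and scatters. For smooth data, the singularities lie on the light cones issued from a compact set of times. In three dimensions this set has zero $\frac{p-5}{p-1}$-dimensional Hausdorff measure. These are analogues of the theorems of Leray and Caffarelli-Kohn-Nirenberg for the Navier-Stokes equations. No smallness and no bound on a critical norm is assumed.
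\end{abstract}

\section{Introduction}

This paper concerns large solutions of the defocusing wave equation
\begin{equation}
\label{NLW}\tag{NLW}
\Box\phi:=-\pa_t^2\phi+\Delta\phi=|\phi|^{p-1}\phi,\qquad (\phi,\pa_t\phi)(0)=(\phi_0,\phi_1)
\end{equation}
on $\R^{1+d}$. Throughout, $d\geq 3$, the power $p>\frac{d+2}{d-2}$ is an odd integer, and $\phi$ is a real or complex valued function of $t$ and $r=|x|$. We normalize the energy as
\[
\En(t)=\int_0^\infty\Big(\frac12|\pa_t\phi|^2+\frac12|\pa_r\phi|^2+\frac{|\phi|^{p+1}}{p+1}\Big)r^{d-1}dr,\qquad \En_0=\En(0).
\]
Set
\[
\beta=\frac{2}{p-1},\qquad \sigma=d-2-\frac{4}{p-1}>0.
\]
The scaling $\phi\mapsto\lambda^\beta\phi(\lambda t,\lambda x)$ preserves \eqref{NLW} and multiplies the energy by $\lambda^{-\sigma}$. The equation is thus energy supercritical: a bound on the energy gives no control at small scales.

\bigskip

For the critical power, global regularity goes back to Struwe \cite{Struwe} in the radial case in $\R^3$, and to Grillakis \cite{Grillakis} and Shatah-Struwe \cite{SS} without symmetry. Above this power the positive results need an extra hypothesis. Kenig-Merle \cite{KM} and Killip-Visan \cite{KV3}, \cite{KVrad} proved scattering assuming that the critical Sobolev norm stays bounded. The works \cite{Tao}, \cite{CH} treat slightly supercritical nonlinearities, special classes of large data are considered in \cite{KS}, \cite{BS}, \cite{DWZ}, and in \cite{DAncona} a ball around the origin is removed.

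Some hypothesis is in fact necessary. Shao-Wei-Zhang \cite{SWZ1} and Buckmaster-Chen \cite{BC} constructed complex valued solutions that blow up in dimensions $d\geq 4$. Blow-up from real, smooth, radial, compactly supported data was recently obtained by Cadiot-Ionescu-Palasek \cite{CIP} for $(d,p)=(10,5)$, and by Shao-Wei-Zhang \cite{SWZ2} for $d=4,5$ and large odd $p$. With nonsmooth radial data of finite energy, the supremum can become infinite for every supercritical power \cite[Appendix A]{CIP}.

\bigskip

On the other hand, weak solutions exist for all time by the work of Segal \cite{Segal} and Strauss \cite{Strauss}. One is led to ask what they look like after a singularity has formed. For the Navier-Stokes equations there is a classical answer. Leray \cite{Leray} showed that his weak solutions are smooth after a time determined by the energy, and Scheffer \cite{Scheffer} and Caffarelli-Kohn-Nirenberg \cite{CKN} bounded the Hausdorff measure of the singular set. Those proofs rest on the smoothing effect of viscosity. The wave equation has no such effect, and we know of no counterpart of these theorems for \eqref{NLW}. Our purpose is to prove both in the radial class.

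\bigskip

Let $(\phi_0,\phi_1)\in (H^1\cap L^{p+1})\times L^2$ be radial and supported in $\{r\leq R\}$. By a \textsl{Leray solution} we mean a radial distributional solution of \eqref{NLW} on $t>0$, such that $(\phi,\pa_t\phi)$ is weakly continuous from $[0,\infty)$ to $H^1\times L^2$, takes the given data, and satisfies the strong energy inequality
\begin{equation}
\label{SEI}
\En(t)\leq \En(s)\quad\text{for all } t\geq s,\quad\text{for } s=0 \text{ and for almost every } s>0.
\end{equation}
Times $s$ for which \eqref{SEI} holds are called \textsl{admissible}. The classical constructions give $s=0$ only, so we include a proof of the following fact.

\begin{thm}
\label{thm:exist}
For all data as above there is a Leray solution.
\end{thm}

Our main results apply to every Leray solution.

\begin{thm}
\label{thm:late}
Let $\phi$ be a Leray solution with data supported in $\{r\leq R\}$. Then the following hold.
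\begin{itemize}
\item[1.] Eventual regularity: with a constant $C$ depending only on $d$ and $p$,
\[
\phi\in C^\infty\big(\{t-r>T_*\}\big),\qquad T_*=R+C\En_0^{1/\sigma}.
\]
\item[2.] Pointwise decay: there are $K$, $T_1$ depending only on $d$, $p$, $R$, $\En_0$ such that
\[
|\phi(t,x)|\leq K\,t^{-\frac{d-1}{2}}(1+|t-r|)^{-\frac12},\qquad t\geq T_1,\quad x\in\R^d.
\]
\item[3.] Scattering: there is a finite energy solution $\phi_+$ of $\Box\phi_+=0$ with
\[
\lim_{t\to\infty}\|\nabla_{t,x}(\phi-\phi_+)(t)\|_{L^2(\R^d)}=0.
\]
\end{itemize}
\end{thm}

\begin{thm}
\label{thm:partial}
Assume in addition that the data are smooth. Let $\Sigma$ be the set of times $t>0$ such that $\phi$ is not smooth near the point $(t,0)$. Then $\Sigma$ is a compact subset of $(0,T_*]$, the solution is smooth on $\{t>0,\ t-r\notin\Sigma\}$, and the $\sigma$-dimensional Hausdorff measure of $\Sigma$ vanishes:
\[
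\Ha^\sigma(\Sigma)=0.
\]
\end{thm}

Some comments are in order.

\begin{remark}
Theorem \ref{thm:late} applies to the compactly supported radial blow-up data of \cite{CIP}, \cite{SWZ2}. The blow-up found there is therefore transient: however it is continued as a Leray solution, the solution ends up bounded and asymptotically free.
\end{remark}

\begin{remark}
The term $R$ in $T_*$ accounts for singularities of the data that focus at the origin, as they do for the linear equation. The term $\En_0^{1/\sigma}$ is the only length that can be formed from the energy. It corresponds to Leray's bound for the last singular time.
\end{remark}

\begin{remark}
For $d=3$ one has $\sigma=\frac{p-5}{p-1}<1$ for all $p$. For instance, the singular times of the septic equation have dimension at most $\frac13$. For $(d,p)=(4,5)$ and $(5,3)$ we get that $\Sigma$ has Lebesgue measure zero. In the remaining cases $\sigma>1$, and the statement $\Ha^\sigma(\Sigma)=0$ carries no information.
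\end{remark}

\begin{remark}
We do not claim that Leray solutions are unique or conserve energy. Radial symmetry is essential to the proof. The parity of $p$ is used only to make the nonlinearity a polynomial in $\phi$ and $\bar\phi$.
\end{remark}

Our energy flux decay estimate follows the work of Yang \cite{Yang} on large solutions of the Maxwell-Klein-Gordon equations, which builds on the method of Dafermos-Rodnianski \cite{DR}. As there, when the multipliers $\pa_t$, $h(r)\pa_r$ and $r^\gamma(\pa_t+\pa_r)$ are applied to the full nonlinear energy momentum tensor, they give decay estimates whose constants do not depend on the size of the solution. Our regularity argument resembles that work in that the interior is governed by the flux of the good null components. This flux does not register the bad part of the solution, which in \cite{Yang} is the charge.

Here the bad part is the singular outgoing wave, and the good component is the derivative along $L=\pa_t+\pa_r$. Since the constants are independent of the size, the estimates can be used at \emph{every scale}. We show that the energy in a ball of radius $\rho$ forgets its past on the time scale $\rho$, even if the solution is singular in the ball. What remains is determined by the $L$-derivative on the boundary. In turn, all $L$-derivatives are transported inward from larger radii, and the outgoing singularities cannot destroy their regularity. Alternating these two facts replaces parabolic smoothing. Each step reduces the radius by a fixed factor and costs a time comparable to the radius, so the process reaches the axis in finite time.

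Several other ingredients are borrowed. The local decay estimate is a variant of Morawetz's multiplier arguments \cite{Mor1}, \cite{Mor2}. Integration along characteristics is a familiar tool for radial waves, see for example \cite{KM}, \cite{Shen}. The compactness step follows the pattern of Lin's proof \cite{Lin} of the Caffarelli-Kohn-Nirenberg theorem, and the final covering argument is that of \cite{CKN}.

\bigskip

Section \ref{sec:prelim} derives the multiplier estimates. Section \ref{sec:away} treats the region away from the axis and proves Theorem \ref{thm:exist}. Section \ref{sec:near} contains the regularity criterion at the axis. Theorems \ref{thm:late} and \ref{thm:partial} are proved in the last two sections.

\section{Preliminaries and multiplier identities}
\label{sec:prelim}

We write $X\les Y$ if $X\leq CY$ with $C$ depending only on $d$ and $p$, unless stated otherwise. Put
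\[
u=t-r,\quad v=t+r,\quad L=\pa_t+\pa_r,\quad \Lb=\pa_t-\pa_r,
\]
\[
\kappa=\frac{d-1}{2},\quad c=\kappa(\kappa-1)\geq0,\quad q=\kappa(p-1)>2,\quad k=d+1.
\]
Note that $\sigma=2\kappa-1-2\beta$. In $r>0$ the function $\psi=r^\kappa\phi$ solves
\begin{equation}
\label{eqpsi}
\Lb L\psi=-G,\qquad G=c\,r^{-2}\psi+r^{-q}|\psi|^{p-1}\psi.
\end{equation}
Define
\[
V=\frac{c|\psi|^2}{2r^2}+\frac{|\psi|^{p+1}}{(p+1)r^q},\qquad e=\frac{|L\psi|^2+|\Lb\psi|^2}{4}+V,\qquad m=\frac{|L\psi|^2-|\Lb\psi|^2}{4},
\]
\[
E(t,\rho)=\int_0^\rho e(t,r)\,dr.
\]
Let $V_r$ be the derivative of $V$ in $r$ with $\psi$ held fixed. Then
\begin{equation}
\label{signV}
2V\leq -rV_r\leq qV,\qquad |m|\leq e-V.
\end{equation}
By Hardy's inequality $\psi(t,\cdot)\in H^1_0(0,\infty)$, and an integration by parts gives $\En(t)=E(t,\infty)$. Moreover
\begin{equation}
\label{point}
|\psi(t,r)|^2\leq 2rE(t,r),\qquad \int_0^\rho\big(|\pa_t\phi|^2+|\pa_r\phi|^2+r^{-2}|\phi|^2\big)r^{d-1}dr\les E(t,\rho).
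\end{equation}
The quantities $\rho^{-\sigma}E(t,\rho)$ and $r^{j+\beta-\kappa}|L^j\psi|$ are invariant under scaling.

A bound for $\pa_t\psi$, $\pa_r\psi$ in $L^\infty_tL^2_r$ gives a bound for the $C^{1/2}$ seminorm of $\psi$ in $(t,r)$. So $G$ is continuous in $r>0$. By d'Alembert's formula, $\psi$ is locally in $r>0$ the sum of an $H^1$ function of $u$, an $H^1$ function of $v$ and a $C^1$ function. Hence, by mollification, the conservation laws
\begin{equation}
\label{laws}
\pa_te=\pa_rm,\qquad \pa_tm=\pa_r(e-2V)+V_r
\end{equation}
hold in $r>0$, and can be integrated over regions bounded by lines on which $t$, $r$, $u$ or $v$ is constant. The first law gives finite speed of propagation: $\phi=0$ for $r\geq t+R$.

We will use two remarks about the axis. A Lipschitz multiplier of size $O(r)$ can be used in \eqref{laws} down to $r=0$. Indeed, cutting it off on $\delta\leq r\leq 2\delta$ produces an error $O(\int E(t,2\delta)dt)$ over a bounded time interval, and this tends to zero with $\delta$. Also, if $z\in H^1_{loc}$, $g\in L^1_{loc}$ and $\Box z=g$ away from the axis, then $\Box z=g$ across the axis. This is because the gradient of a cutoff at radius $\delta$ has norm $O(\delta^{(d-2)/2})$ in $L^2(\R^d)$.

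\subsection{The multiplier $r^\gamma L$}

Adding the two laws gives $\Lb(\frac12|L\psi|^2)+LV=V_r$. By \eqref{signV}, for $\gamma=1,2$,
\begin{equation}
\label{rgamma}
\Lb\Big(\frac12r^\gamma|L\psi|^2\Big)+L(r^\gamma V)\leq -r^{\gamma-1}\Big(\frac\gamma2|L\psi|^2+(2-\gamma)V\Big).
\end{equation}
On the part of the outgoing cone $\{t=u+r\}$ that lies in $t\geq0$, define
\[
I_\gamma(u)=\int r^\gamma|L\psi|^2dr,\qquad \Fl(u)=\int\Big(\frac12|L\psi|^2+V\Big)dr.
\]
Integrate \eqref{rgamma} with $\gamma=2$ from the initial surface up to a cone, and with $\gamma=1$ between two cones. The flux through $\{v=const\}$ is nonnegative and is dropped. We find
\begin{equation}
\label{I2}
\sup_{u\geq-R}I_2(u)\leq 2R^2\En_0,\qquad \int_0^\infty I_1(u)\,du\leq 2R^2\En_0,
\end{equation}
and $I_1(u_2)+\int_{u_1}^{u_2}\Fl\,du\leq I_1(u_1)$ for $0\leq u_1\leq u_2$. In particular $I_1$ is nonincreasing, so that
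\begin{equation}
\label{intF}
\int_u^\infty\Fl(u')\,du'\leq I_1(u)\leq 2R^2\En_0\,u^{-1},\qquad u>0.
\end{equation}

\subsection{The multiplier $h\,\pa_r$}

For a Lipschitz function $h(t,r)=O(r)$, the second law in \eqref{laws} yields
\begin{equation}
\label{hid}
\frac{d}{dt}\int_0^\infty hm\,dr=\int_0^\infty\big(m\,\pa_th-(e-2V)\,\pa_rh+hV_r\big)dr.
\end{equation}
Take $h=\min(r,\rho)$. By \eqref{signV} the right side is at most $-E(t,\rho)-2\rho\int_\rho^\infty r^{-1}Vdr$, while $|\int hm\,dr|\leq\rho\En_0$. This gives the integrated local energy estimates
\begin{equation}
\label{ILE}
\int_0^\infty E(t,\rho)\,dt\leq 2\rho\,\En_0,\qquad \int_0^\infty\!\!\int_0^\infty\frac{V}{r}\,drdt\leq\En_0.
\end{equation}

\subsection{The multiplier $\pa_t$ and decay of the local energy}

The first law in \eqref{laws} gives
\begin{equation}
\label{extflux}
\int_\rho^\infty e(t,r)\,dr=\int_\rho^\infty e(s,r)\,dr-\int_s^tm(\tau,\rho)\,d\tau.
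\end{equation}
It also shows that $\int_\rho^\infty e(t,r)dr\geq\int_{\rho+t-s}^\infty e(s,r)dr$. Subtracting these from \eqref{SEI}, we obtain for admissible $s$ and all $t\geq s$
\begin{equation}
\label{locen}
E(t,\rho)\leq E(s,\rho)+\int_s^tm(\tau,\rho)\,d\tau,\qquad E(t,\rho)\leq E(s,\rho+t-s).
\end{equation}

\begin{lem}
\label{lem:decay}
For all $\rho>0$, admissible $s$ and $t\geq s$,
\[
E(t,\rho)\leq 3\exp\Big(-\frac{t-s}{3\rho}\Big)E(s,\rho)+\frac34\int_s^t\exp\Big(-\frac{t-\tau}{3\rho}\Big)|L\psi(\tau,\rho)|^2d\tau.
\]
\end{lem}

\begin{proof}
Let $P(t)=\int_0^\rho rm\,dr$ and $H(t)=2\rho E(t,\rho)+P(t)$. Then $\rho E\leq H\leq 3\rho E$. By \eqref{laws} and \eqref{signV},
\[
P'(t)=\rho\,(e-2V)(t,\rho)-\int_0^\rho(e-2V-rV_r)\,dr\leq\frac\rho4\big(|L\psi|^2+|\Lb\psi|^2\big)(t,\rho)-E(t,\rho).
\]
Add $2\rho$ times the first inequality in \eqref{locen}. The total coefficient of $|\Lb\psi|^2$ is $-\frac\rho4$, so
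\[
H(t)\leq H(s)+\int_s^t\Big(\frac{3\rho}{4}|L\psi(\tau,\rho)|^2-\frac{H(\tau)}{3\rho}\Big)d\tau.
\]
This holds for every admissible $s$ and all $t\geq s$. Almost every time is admissible, so Gronwall's inequality applies and gives the claim.
\end{proof}

\section{Estimates away from the axis}
\label{sec:away}

The next lemma says that singularities carried by $\Lb\psi$ do not affect the $L$-derivatives.

\begin{lem}
\label{lem:transport}
Consider a compact incoming null segment in $\{t>0,\ r>0\}$, and suppose that $\psi$ is smooth near its past endpoint. Then all $L^j\psi$ are continuous near the segment. Along it, for $j\geq1$,
\begin{equation}
\label{transport}
L^j\psi(v-r,r)=L^j\psi(v-r_1,r_1)-\int_r^{r_1}(L^{j-1}G)(v-s,s)\,ds.
\end{equation}
In the same way, all $\Lb^j\psi$ are continuous near an outgoing segment if $\psi$ is smooth near its past endpoint. On an open subset of $\{r>0\}$ where all $L^j\psi$ and $\Lb^j\psi$ are continuous, $\psi$ is smooth.
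\end{lem}

\begin{proof}
In the coordinates $(u,v)$ we have $L=2\pa_v$, and near the segment
\[
L\psi(u,v)=L\psi(u_1,v)-\frac12\int_{u_1}^uG(u',v)\,du',
\]
where the first term is smooth in $v$. If $\psi,\dots,L^j\psi$ are continuous, then so is $L^jG$, and hence so is $L^{j+1}\psi$. Formula \eqref{transport} is the integrated form of $\Lb L^j\psi=-L^{j-1}G$. The outgoing case is symmetric. The last assertion holds because $L^{2j}+\Lb^{2j}$ is elliptic in $(t,r)$ for every $j$.
\end{proof}

Since $\psi=0$ for $r\geq t+R$, all $L^j\psi$ are continuous in $\{v>R,\ t>0,\ r>0\}$ for any Leray solution.

The function $L^{j-1}G$ is a linear combination of terms
\begin{equation}
\label{terms}
r^{i-j-1}L^i\psi\quad(0\leq i<j)\qquad\text{and}\qquad r^{-q-(j-1-J)}\prod_{a=1}^pL^{j_a}\psi\quad\Big(J=\sum_a j_a<j\Big),
\end{equation}
with some factors conjugated. Only derivatives of order less than $j$ appear, so \eqref{transport} can be estimated by induction on $j$. For example, suppose that $A\leq1$, that $|\psi|\leq 2A$ on an incoming segment $\delta\leq r\leq1$, and that $|L^j\psi|\leq A$ at $r=1$ for $1\leq j\leq k$. Then on the segment
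\begin{equation}
\label{crude}
|L^j\psi|\leq C_\delta A,\qquad 0\leq j\leq k,
\end{equation}
and the nonlinear terms in \eqref{terms} are bounded by $C_\delta A^p$.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Multiply the data by a cutoff that vanishes for $r\leq\frac1n$ and equals one for $r\geq\frac2n$. Solve \eqref{eqpsi} in $r>\frac1n$ with the Dirichlet condition. This is a one dimensional problem with a locally Lipschitz nonlinearity on $H^1$ and a positive conserved energy, so it has a global solution $\psi_n$. Extend $\psi_n$ by zero. Its energy $\En_n$ tends to $\En_0$ by Hardy's inequality. In the derivation of \eqref{ILE} the boundary contributes $-\frac12h|\pa_r\psi_n|^2\leq0$, and therefore
\begin{equation}
\label{ILEn}
\int_0^\infty E_n(t,\rho)\,dt\leq2\rho\,\En_n.
\end{equation}
Along a subsequence, $\psi_n\to\psi$ locally uniformly, and the first derivatives converge weakly in $L^2_r$ at each time. The limit $\phi=r^{-\kappa}\psi$ solves \eqref{NLW} off the axis, hence everywhere. It is weakly continuous, takes the data, and satisfies $\En(t)\leq\En_0$.

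Fix $\delta>0$. For large $n$,
\[
L\psi_n(\tau,\delta)=L\psi(0,\tau+\delta)-\int_0^\tau G_n(\tau',\tau+\delta-\tau')\,d\tau',
\]
so $L\psi_n(\cdot,\delta)$ converges strongly in $L^2_{loc}$. Energy conservation gives
\[
\int_s^tm_n(\tau,\delta)\,d\tau=E_n(t,\delta)-E_n(s,\delta)\geq-E_n(s,\delta).
\]
Thus $\Lb\psi_n(\cdot,\delta)$ is bounded in $L^2_{loc}$, and it converges weakly to $\Lb\psi(\cdot,\delta)$. By lower semicontinuity,
\[
\int_s^tm(\tau,\delta)\,d\tau\geq-g_\delta(s),\qquad g_\delta(s):=\liminf_{n\to\infty} E_n(s,\delta).
\]
Now \eqref{extflux} shows that $\int_\delta^\infty e(t,r)dr\leq\En(s)+g_\delta(s)$. The function $g_\delta$ decreases as $\delta\downarrow0$, and $\int g_\delta\,ds\leq2\delta\En_0$ by \eqref{ILEn} and Fatou's lemma. So $g_\delta(s)\to0$ for almost every $s$, which proves \eqref{SEI}.
\end{proof}

\section{Estimates near the axis}
\label{sec:near}

We measure the solution at radius $\rho$ by the scale invariant quantities
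\[
a(t,\rho)=\big(\rho^{-\sigma}E(t,\rho)\big)^{\frac12}+\sum_{j=1}^k\rho^{j+\beta-\kappa}|L^j\psi(t,\rho)|,\qquad A(t_0,\rho)=\sup_{|t-t_0|\leq5\rho}a(t,\rho).
\]
The goal of this section is the following criterion.

\begin{prop}
\label{prop:eps}
There is $\epsilon>0$, depending only on $d$ and $p$, with the following property. Let $\phi$ be a Leray solution and $t_0>5\rho$. Assume that all $L^j\psi$ are continuous in $\{|t-t_0|\leq5\rho,\ 0<r\leq\rho\}$ and that $A(t_0,\rho)\leq\epsilon$. Then $\phi$ is smooth in $\{|t-t_0|+r<\rho\}$, and
\[
|\phi|\les\rho^{-\beta}A(t_0,\rho)\quad\text{in }\{|t-t_0|+r<\rho/2\}.
\]
\end{prop}

We begin with a linear fact. Let $D_b=\{|t|+|x|<b\}\subset\R^{1+d}$.

\begin{lem}
\label{lem:linear}
Let $N$ be an integer, $1\leq s\leq N$ and $0<b'<b$. Suppose that $z\in H^1(D_b)$ is radial, $\Box z\in H^{s-1}(D_b)$ and $L^Nz\in L^2_{loc}(D_b\cap\{r>0\})$. Then $z\in H^s_{loc}(D_b)$. Moreover there are $C,\delta>0$, independent of $z$, such that
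\[
\|z\|_{H^s(D_{b'})}\leq C\big(\|z\|_{H^1(D_b)}+\|\Box z\|_{H^{s-1}(D_b)}+\|L^Nz\|_{L^2(D_b\cap\{r>\delta\})}\big).
\]
\end{lem}

\begin{proof}
We use microlocal elliptic regularity and H\"ormander's propagation theorem \cite[Sections 18.1 and 26.1]{Hor}. The latter states that if $\Box z\in H^{s-1}_{loc}$, and $z$ is microlocally in $H^s$ at one point of a null bicharacteristic segment, then it is so at all points of the segment.

At noncharacteristic covectors $z$ is microlocally in $H^{s+1}$. Off the axis, a covector which is not a multiple of $du$ pairs nontrivially with $L$ or with a rotation field. Since $L^Nz\in L^2_{loc}$ and rotations annihilate $z$, we get that $z$ is microlocally in $H^N$ there. There remain the null covectors on the axis and the multiples of $du$ off the axis. Followed to the past, the bicharacteristic through such a covector stays in $D_b$ until it has crossed the axis. Just past the crossing its covector is a multiple of $dv$, where $z$ is already known to be in $H^N$. Hence $z\in H^s_{loc}(D_b)$.

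The functions satisfying the hypotheses form a Fr\'echet space. The estimate follows from the closed graph theorem, applied to the restriction map into $H^s(D_{b'})$.
\end{proof}

The main step passes from one radius to a smaller one.

\begin{lem}
\label{lem:step}
There are $\theta\in(0,\frac18]$ and $\epsilon\in(0,1]$, depending only on $d$ and $p$, such that the following holds. Let $\phi$ be a Leray solution and $t>3\rho$. If all $L^j\psi$ are continuous in $[t-3\rho,t+3\rho]\times(0,\rho]$, and $A:=\sup_{|s-t|\leq3\rho}a(s,\rho)\leq\epsilon$, then
\[
a(t,\theta\rho)\leq\theta^{7\beta/8}A.
\]
\end{lem}

\begin{proof}
Translate and rescale so that $t=0$ and $\rho=1$. The case $A=0$ is trivial. We claim that there is $C_*=C_*(d,p)$ such that, for every $\theta\in(0,\frac18]$, every sequence of such solutions with $0<A_n\to0$ has a subsequence along which
\begin{equation}
\label{claim}
\limsup_{n\to\infty}A_n^{-1}a_n(0,\theta)\leq C_*\theta^\beta.
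\end{equation}
The lemma then follows by contradiction, once $\theta$ is fixed with $C_*\theta^{\beta/8}<1$.

Put $\chi_n=\psi_n/A_n$. The first derivatives of $\chi_n$ are bounded in $L^\infty_tL^2_r$ on $[-3,3]\times[0,1]$, and $\chi_n(t,0)=0$. So a subsequence converges uniformly there to some $\chi$. Every point of
\[
\mathcal T=\{0<r\leq1,\ -2\leq v\leq3\}
\]
is joined to $\{r=1,\ |t|\leq3\}$ by an incoming segment in $\mathcal T$. By \eqref{point} and \eqref{crude},
\begin{equation}
\label{chin}
|L^j\chi_n|\leq C_\delta\quad\text{on }\mathcal T\cap\{r\geq\delta\},\qquad 0\leq j\leq k,
\end{equation}
and the nonlinear terms in the transport equations for $L^j\chi_n$ are $O_\delta(A_n^{p-1})$. For $1\leq j<k$, both the $L$ and the $\Lb$ derivative of $L^j\chi_n$ are thus locally bounded, uniformly in $n$. Hence $L^j\chi_n\to L^j\chi$ locally uniformly in the interior of $\mathcal T$ for $j<k$.

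Let $z=r^{-\kappa}\chi$. By Hardy's inequality $\|z\|_{H^1(D_1)}\les1$. We have $\Box z=0$ off the axis, and so in all of $D_1$. By \eqref{chin}, $L^kz$ is bounded on $D_1\cap\{r>\delta\}$ by a constant depending only on $d$, $p$, $\delta$. Lemma \ref{lem:linear} gives $\|z\|_{H^k(D_{1/2})}\les1$. Since $k-\frac{d+1}2=\kappa+1$, the derivatives of $z$ of order at most $\lfloor\kappa\rfloor$ are $O(1)$ on $D_{1/2}$.

For $0<r\leq\frac18$ set
\[
b_j(r)=\limsup_{n\to\infty}\ \sup_{|v|\leq1/8}|L^j\chi_n(v-r,r)|.
\]
The points involved lie in $D_{1/2}$. We show that
\begin{equation}
\label{bj}
b_j(r)\les r^{\kappa-j},\qquad 0\leq j\leq k.
\end{equation}
For $j\leq\lfloor\kappa\rfloor$ this follows from $\chi=r^\kappa z$ and the uniform convergence. For $\kappa<j\leq k$ we use \eqref{transport} with $r_1=\frac18$, together with \eqref{terms} and \eqref{chin}. By induction,
\[
b_j(r)\les1+\sum_{i<j}\int_r^{1/8}s^{i-j-1}b_i(s)\,ds\les1+\int_r^{1/8}s^{\kappa-j-1}ds\les r^{\kappa-j}.
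\]

By \eqref{bj}, the derivative terms in $A_n^{-1}a_n(0,\theta)$ are $O(\theta^\beta)$ in the limit. For the energy term, apply Lemma \ref{lem:decay} at radius $\theta$, starting from an admissible time $s_n\in(-\frac18,-\frac1{16})$. We have $E_n(s_n,\theta)\leq A_n^2$, and $|\tau+\theta|\leq\frac18$ for $s_n\leq\tau\leq0$. Therefore
\[
\limsup_{n\to\infty}A_n^{-2}\theta^{-\sigma}E_n(0,\theta)\les\theta^{-\sigma}\exp\Big(-\frac1{48\theta}\Big)+\theta^{1-\sigma}b_1(\theta)^2\les\theta^{2\beta}.
\]
This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
Take $\epsilon$, $\theta$ from Lemma \ref{lem:step}. Normalize to $t_0=0$, $\rho=1$, and write $A=A(0,1)$. Let $\tau_0=5$ and $\tau_{n+1}=\tau_n-3\theta^n$, so that $\tau_n>1$ for all $n$. By Lemma \ref{lem:step} and induction,
\[
a(t,\theta^n)\leq\theta^{7\beta n/8}A\qquad\text{for }|t|\leq\tau_n.
\]
For $|t|\leq1$ and $\theta^{n+1}\leq r\leq\theta^n$, it follows from \eqref{point} that
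\[
r^{2\beta}|\phi|^2\leq2r^{-\sigma}E(t,\theta^n)\les r^{7\beta/4}A^2.
\]
Thus $|\phi|\les Ar^{-\beta/8}$ in $D_1$. Let $\ell=2(d+1)(p-1)$. Since $\beta\ell/8=\frac{d+1}2<d$, we obtain
\[
\|\phi\|_{L^\ell(D_1)}+\|\phi\|_{H^1(D_1)}\les A.
\]

The fractional Leibniz rule \cite{GO} on $\R^{1+d}$ gives, for $s\geq1$,
\[
\||w|^{p-1}w\|_{W^{s,\ell_1}}\leq C_s\|w\|_{L^\ell}^{p-1}\|w\|_{H^s},\qquad \frac1{\ell_1}=\frac12+\frac{p-1}{\ell}=\frac12+\frac1{2(d+1)},
\]
and $W^{s,\ell_1}\subset H^{s-\frac12}$ by Sobolev embedding. Apply this to cutoffs of $\phi$. If $\phi\in H^s_{loc}(D_1)$, then $\Box\phi\in H^{s-\frac12}_{loc}(D_1)$. All $L^N\phi$ are continuous off the axis, so Lemma \ref{lem:linear} gives $\phi\in H^{s+\frac12}_{loc}(D_1)$. Hence $\phi$ is smooth in $D_1$.

Finally, $|L^k\phi|\leq C_\delta A$ on $D_1\cap\{r>\delta\}$ by \eqref{crude}, and $A\leq1$. Running the same steps from $s=1$ to $s=k$ on finitely many nested sets $D_b$, now with the estimate of Lemma \ref{lem:linear}, gives $\|\phi\|_{H^k(D_{1/2})}\les A$. This controls the supremum.
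\end{proof}

\section{Regularity and decay at late times}

We prove Theorem \ref{thm:late}. We may assume $\En_0>0$.

\subsection{Eventual regularity}

Let $\rho=C_1\En_0^{1/\sigma}$, with $C_1\geq1$ to be chosen. We claim that
\begin{equation}
\label{Ljlate}
|L^j\psi|\les\En_0^{\frac12}r^{\frac12-j}\quad\text{in }\{t>0,\ v>R,\ r\geq\rho\},\qquad 0\leq j\leq k.
\end{equation}
The case $j=0$ is \eqref{point}. Assume the bound for all orders less than $j$. For $r\geq\rho$,
\[
r^{-q}(\En_0r)^{\frac{p-1}2}=r^{-2}(\En_0r^{-\sigma})^{\frac{p-1}2}\leq r^{-2},
\]
so every term in \eqref{terms} is $O(\En_0^{1/2}r^{-j-1/2})$. An incoming line with $v>R$ starts in the region where $\psi=0$. Integrating \eqref{transport} from there proves \eqref{Ljlate}.

For $t_0>T_*:=R+5\rho$ it follows that $A(t_0,\rho)\les(\En_0\rho^{-\sigma})^{1/2}=C_1^{-\sigma/2}$. Fix $C_1=C_1(d,p)$ so large that $A(t_0,\rho)\leq\epsilon$. By Proposition \ref{prop:eps}, $\phi$ is smooth near $(t_0,0)$. By Lemma \ref{lem:transport}, all $\Lb^j\psi$ are continuous in $\{u>T_*,\ r>0\}$. The $L^j\psi$ are continuous there as well. Hence $\phi$ is smooth in $\{u>T_*\}$.

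\subsection{Pointwise decay and scattering}

In this subsection the constants may also depend on $R$ and $\En_0$. For $u>T_*$ the solution is classical, and the energy identity gives
\[
E(t,t-u)=\int_0^{t-u}\Big(\frac12|L\psi|^2+V\Big)(u+r,r)\,dr.
\]
So $\Fl(u)=\lim_{t\to\infty}E(t,t-u)$ is nonincreasing for $u>T_*$. By \eqref{intF},
\begin{equation}
\label{fluxdecay}
E(t,t-u)\leq\Fl(u)\leq8R^2\En_0\,u^{-2},\qquad t>u>2T_*.
\end{equation}
For $u>2T_*$, integrate $L\psi$ along the outgoing cone from the axis and split the integral at $r=u$. By \eqref{fluxdecay} and \eqref{I2},
\[
|\psi|\leq\big(2u\,\Fl(u)\big)^{\frac12}+\big(I_2(u)/u\big)^{\frac12}\les u^{-\frac12}.
\]
For $-R\leq u\leq2T_*$ and $r\geq R$, integrate from $r=R$ instead. Then \eqref{point} and \eqref{I2} give $|\psi|\les1$. Altogether
\begin{equation}
\label{psidecay}
|\psi|\les(1+|u|)^{-\frac12},\qquad r\geq R.
\end{equation}
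This is the required decay in the region $r\geq t/40$, $t\geq40R$.

Now let $t_0$ be large and $\rho=t_0/20$. Consider the incoming lines that reach $\{r=\rho,\ |t-t_0|\leq5\rho\}$. On their parts with $r\geq\rho$, the radius is comparable to $t_0$, and $\int|\psi|\,dr\les t_0^{1/2}$ by \eqref{psidecay}. We claim that $|L^j\psi|\les t_0^{-j-1/2}$ there for $1\leq j\leq k$. If this is known for the lower orders, then \eqref{terms}, $q>2$ and $|\psi|\les1$ give
\[
|L^{j-1}G|\les t_0^{-j-1}\big(|\psi|+t_0^{-\frac12}\big),
\]
and \eqref{transport} gives the claim for $j$.

Combining the claim with \eqref{fluxdecay}, we get $A(t_0,\rho)\les t_0^{-1-\sigma/2}$. For large $t_0$, Proposition \ref{prop:eps} yields
\[
|\phi(t_0,x)|\les t_0^{-\beta-1-\frac\sigma2}=t_0^{-\frac d2},\qquad r<t_0/40.
\]
This completes the proof of part 2.

Part 2 and the support property imply $\|\phi(t)\|_{L^2}^2\les\log t$ for large $t$. Hence
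\[
\||\phi|^{p-1}\phi(t)\|_{L^2}\les t^{-q}(\log t)^{\frac12},
\]
which is integrable because $q>2$. Part 3 follows from Duhamel's formula. \qed

\section{The size of the singular set}

We turn to Theorem \ref{thm:partial}. For smooth data, the local theory provides a smooth radial solution on some interval $[-t_1,0]$. Join it to $\phi$ and translate time by $t_1$. The result is a Leray solution which is smooth for $0\leq t\leq t_1$, with the original initial time now at $t_1$. We work with this solution from now on. By Lemma \ref{lem:transport}, all $L^j\psi$ are continuous in $\{t>0,\ r>0\}$. Write
\[
Q_\rho(t_0)=\{|t-t_0|\leq\rho,\ 0\leq r\leq\rho\}.
\]

\begin{prop}
\label{prop:crit}
Let $t_0>0$. Suppose that
\begin{equation}
\label{hyp}
M:=\limsup_{\rho\to0}\rho^{-\sigma}\sup_{|t-t_0|\leq\rho}E(t,\rho)<\infty,\qquad \lim_{\rho\to0}\rho^{-1-\sigma}\iint_{Q_\rho(t_0)}V\,drdt=0.
\end{equation}
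Then $\phi$ is smooth near $(t_0,0)$.
\end{prop}

\begin{proof}
Fix $\Lambda\geq7$. For small $r$ define
\[
y_j(r)=r^{j+\beta-\kappa}\sup_{|v-t_0|\leq\Lambda r}|L^j\psi(v-r,r)|.
\]
By the first hypothesis, the rescaled functions $\rho^{\beta-\kappa}\psi(t_0+\rho t,\rho r)$ are bounded in $C^{1/2}$ on $Q_{\Lambda+1}(0)$ for small $\rho$. By the second, they tend to zero in $L^{p+1}$ on this set, and therefore uniformly. Thus $y_0(r)\to0$ as $r\to0$.

We next show that $y_j(r)\to0$ for all $j\leq k$. Choose $r_0$ so small that $y_0\leq1$ on $(0,2r_0]$ and that the region $\{|v-t_0|\leq\Lambda r,\ r\leq2r_0\}$ lies in $t>0$. For $r\leq r_0$ put
\[
\eta(r)=\sup_{[r,2r]}y_0,\qquad Y(r)=\sup_{[r,2r]}y_k.
\]
The condition $|v-t_0|\leq\Lambda r$ is preserved when $r$ increases along an incoming or an outgoing line. Interpolation of derivatives on the outgoing segment from radius $r$ to radius $2r$ gives
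\begin{equation}
\label{interp}
y_j\les\eta^{1-\frac jk}(\eta+Y)^{\frac jk},\qquad 0\leq j\leq k.
\end{equation}
Each term of $L^{k-1}G$ in \eqref{terms} carries at most $k-1$ derivatives of $\psi$. Since $\eta\leq1$, it follows that
\[
r^{k+1+\beta-\kappa}|L^{k-1}G|\les\eta^{\frac1k}(1+Y)^{1-\frac1k}.
\]
With $\alpha=k+\beta-\kappa>0$, formula \eqref{transport} now gives
\begin{equation}
\label{yk}
y_k(r)\leq\Big(\frac r{r_0}\Big)^\alpha y_k(r_0)+C\int_r^{r_0}\Big(\frac rs\Big)^\alpha\eta(s)^{\frac1k}\big(1+Y(s)\big)^{1-\frac1k}\frac{ds}s.
\end{equation}
The function $y_k$ is locally bounded on $(0,2r_0]$, and the right side is sublinear in $Y$. Taking the supremum over $[\delta,r_0]$ therefore bounds $y_k$ independently of $\delta$. Since $\eta(s)\to0$, a second use of \eqref{yk} shows that $y_k(r)\to0$. By \eqref{interp}, $y_j(r)\to0$ for all $j\leq k$.

Finally apply Lemma \ref{lem:decay} at radius $\rho$, starting from an admissible time $s$ between $t_0-\Lambda\rho$ and $t_0-(\Lambda-1)\rho$. Using $E(s,\rho)\leq E(s,\Lambda\rho)$ and $y_j(\rho)\to0$, we find
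\[
\limsup_{\rho\to0}A(t_0,\rho)^2\leq3\exp\Big(-\frac{\Lambda-6}{3}\Big)\Lambda^\sigma M.
\]
As $\Lambda$ is arbitrary, $A(t_0,\rho)\to0$. Proposition \ref{prop:eps} applies for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
Since $\phi$ is smooth for $t\leq t_1$, estimate \eqref{locen} gives
\[
\sup_{|t-t_1|\leq\rho}E(t,\rho)\leq E(t_1-\rho,3\rho)=O(\rho^{d-2})=o(\rho^\sigma).
\]
So \eqref{hyp} holds at $t_1$, and $\Sigma$ stays away from the original initial time. The set $\Sigma$ is closed, and by Theorem \ref{thm:late} it lies below $T_*$ in the original time variable. Hence it is compact. An outgoing line with $u\notin\Sigma$ starts either near a smooth point of the axis or in $\{t<t_1\}$. By Lemma \ref{lem:transport}, $\phi$ is smooth near every point of such a line.

It remains to verify \eqref{hyp} for $\Ha^\sigma$-almost every $t_0$. By \eqref{ILE},
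\[
d\mu=r^{-1}V\,drdt
\]
is a finite measure. Also by \eqref{ILE}, there is a sequence $\delta_n\to0$ such that the measures $\delta_n^{-1}E(t,\delta_n)\,dt$ converge vaguely to a finite measure $\nu$. We regard $\nu$ as a measure on the axis $\{r=0\}$.

Let $0<b<t_0$, let $\zeta=(b-2r-|t-t_0|)_+$, and let $Z=\{\zeta>0\}$. Use \eqref{hid} with $h=\zeta h_n$, where $h_n=\min(r/\delta_n,1)$, and integrate in time. This gives
\[
\iint_Zh_n\big(2(e-2V)+m\,\pa_t\zeta\big)=\iint\zeta h_n'(e-2V)-\iint\zeta h_nV_r.
\]
By \eqref{signV} and $|\pa_t\zeta|\leq1$, the integrand on the left is at least $h_n(e-3V)$. The right side is at most
\[
\delta_n^{-1}\int\zeta(t,0)E(t,\delta_n)\,dt+qb\,\mu(Z).
\]
Since $\iint_ZV\leq b\,\mu(Z)$, letting $n\to\infty$ gives
\[
\iint_Ze\,drdt\les b\,(\nu+\mu)\big(Q_b(t_0)\big).
\]
If $|t-t_0|\leq\rho$ and $s\in(t_0-2\rho,t_0-\rho)$ is admissible, then $E(t,\rho)\leq E(s,4\rho)$ by \eqref{locen}. Average over $s$ and take $b=10\rho$. For small $\rho$ we obtain
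\begin{equation}
\label{twomeasures}
\sup_{|t-t_0|\leq\rho}E(t,\rho)\les(\nu+\mu)\big(Q_{10\rho}(t_0)\big),\qquad \rho^{-1}\iint_{Q_\rho(t_0)}V\,drdt\leq\mu\big(Q_\rho(t_0)\big).
\end{equation}

For any finite measure $\omega$ on the half plane and any $\lambda,\delta>0$, the Vitali covering lemma gives
\[
\Ha^\sigma\Big(\Big\{t_0:\ \limsup_{\rho\to0}\rho^{-\sigma}\omega\big(Q_\rho(t_0)\big)>\lambda\Big\}\Big)\les\lambda^{-1}\omega(\{r\leq\delta\}).
\]
Take $\omega=\nu+\mu$ and let $\lambda\to\infty$. By \eqref{twomeasures}, the first condition in \eqref{hyp} holds outside an $\Ha^\sigma$-null set. Then take $\omega=\mu$ and let $\delta\to0$. Since $\mu$ gives no mass to the axis, the second condition also holds outside an $\Ha^\sigma$-null set. Proposition \ref{prop:crit} now shows that $\Ha^\sigma(\Sigma)=0$.
\end{proof}

\end{document}
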